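\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hs}{\mathfrak{h}}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{defi*}{Definition}

\title{On the smallest critical exponent of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the infimum of the simple root critical exponent, over all Anosov representations of a cubulated hyperbolic group, is the conformal dimension of its boundary. This follows from a realization theorem: a hyperbolic metric on the group is a uniform limit of first singular value gaps of linear representations if and only if it has visual metrics of every parameter less than one. As an application, we compute the infimum for lattices of right-angled Fuchsian buildings and for graphs of free groups.
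\end{abstract}

\maketitle

\section{Introduction}

This article determines how small the critical exponent of an Anosov representation of a given cubulated hyperbolic group $\Gamma$ can be, when lengths are measured by a simple root. The answer is a quasi-isometry invariant, the conformal dimension of $\partial\Gamma$.

For free groups the infimum is zero, as diverging Schottky groups show. The rate of decay was computed in an example by McMullen \cite{McM98}, and then by Courtois--Guilloux \cite{CG24} and Dang--Mehmeti \cite{DM24}. Lejtreger--Lema \cite{LL26} extended these computations to strongly separated families in higher rank, and observed that only virtually free groups carry such families. We find what replaces zero for the other cubulated groups, and we build representations that approach it.

\subsection{The setup}

Throughout, $\Gamma$ is a non-elementary hyperbolic group, with a finite symmetric generating set $S$ and word length $|\cdot|$. It is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Examples include hyperbolic Coxeter groups, $C'(1/6)$ groups, random groups at density below $1/6$ and closed hyperbolic $3$-manifold groups (see the references in \cite{DFWZ}).

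Let $\kappa$ and $\lambda$ be the Cartan and Jordan projections of $SL_N(\RR)$, and let $\alpha_1(v)=v_1-v_2$ be the first simple root. A representation $\rho:\Gamma\to SL_N(\RR)$ is \emph{projective Anosov} if $\alpha_1(\kappa(\rho(g)))\geq c|g|-C$ for some $c,C>0$. Its \emph{simple root critical exponent} is
$$h_\rho(\alpha_1)=\limsup_{t\to\infty}\frac1t\log\#\{g\in\Gamma:\alpha_1(\kappa(\rho(g)))\leq t\}.$$
These numbers include the exponent $h_\rho(\alpha)$ of every $\Theta$-Anosov representation into a semisimple group, for every $\alpha\in\Theta$, as one sees by composing with a Tits representation. The choice of a root matters. Symmetric powers leave $h_\rho(\alpha_1)$ unchanged, while they make the exponent of $\log\|\rho(g)\|$ as small as we like.

The (Ahlfors regular) \emph{conformal dimension} $\Confdim\partial\Gamma$ is the infimum of those $Q$ for which $\partial\Gamma$ has an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. This invariant goes back to Pansu \cite{Pan89}.

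Let $\mathcal D_\Gamma$ be the set of left-invariant Gromov hyperbolic metrics on $\Gamma$ that are quasi-isometric to the word metric. For $d\in\mathcal D_\Gamma$, let $h(d)$ be the exponential growth rate of its balls, and let $\ell_d(\gamma)=\lim_n d(1,\gamma^n)/n$. For distinct $x,y\in\partial\Gamma$, let $[x,y]\subset\Gamma$ be the union of the word geodesics from $x$ to $y$, and put
$$q_g(x,y)=e^{-d(g,[x,y])},\qquad q_g(x,x)=0.$$

\begin{defi*}
The metric $d\in\mathcal D_\Gamma$ is \emph{admissible} if $q_1$ is within a bounded factor of a metric on $\partial\Gamma$.
\end{defi*}

In other words, $d$ has a visual metric of parameter one. This is a coarse form of having curvature at most $-1$ (compare \cite{BF06}). It holds for orbit metrics of geometric actions on CAT($-1$) spaces \cite{Bou95}, and for small multiples of any $d\in\mathcal D_\Gamma$.

\subsection{Main results}

\begin{thm}\label{thm:A}
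Let $\Gamma$ be a cubulated hyperbolic group. Then
$$\inf_\rho h_\rho(\alpha_1)=\Confdim\partial\Gamma,$$
where $\rho$ ranges over the projective Anosov representations of $\Gamma$ in all dimensions. Moreover, the exponents $h_\rho(\alpha_1)$ are dense in $[\Confdim\partial\Gamma,\infty)$.
\end{thm}

The inequality $h_\rho(\alpha_1)\geq\Confdim\partial\Gamma$ is the easy half, and does not need a cubulation. The substance of the theorem is the existence of nearly optimal representations. We obtain them by characterizing the metrics that a simple root can approximate.

\begin{thm}\label{thm:B}
Let $\Gamma$ be a cubulated hyperbolic group and $d\in\mathcal D_\Gamma$. The following are equivalent.
\begin{enumerate}
\item The metric $\theta d$ is admissible for every $\theta\in(0,1)$.
\item For every $\eta\in(0,1)$ there is a representation $\rho:\Gamma\to SL_N(\RR)$ such that
$$|\alpha_1(\lambda(\rho(\gamma)))-\ell_d(\gamma)|\leq\eta\,\ell_d(\gamma)\quad\text{for all }\gamma\in\Gamma.$$
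\item For every $\eta\in(0,1)$ there are a projective Anosov representation $\rho:\Gamma\to SL_N(\RR)$ and $C>0$ such that
$$|\alpha_1(\kappa(\rho(g)))-d(1,g)|\leq\eta\,d(1,g)+C\quad\text{for all }g\in\Gamma.$$
\end{enumerate}
\end{thm}

In particular, the marked length spectrum of any geometric action of $\Gamma$ on a CAT($-1$) space is a uniform limit of simple root spectra, with no rescaling. The dimension $N$ depends on $\eta$, and we do not estimate it.

The closest earlier result is the theorem of Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} that cubulated hyperbolic groups admit projective Anosov representations. It provides some linear lower bound on the gap $\alpha_1$, whereas Theorem \ref{thm:B} finds the best possible ones. By Glorieux--Monclair--Tholozan \cite{GMT23} and Pozzetti--Sambarino--Wienhard \cite{PSW21}, $h_\rho(\alpha_1)$ bounds the Hausdorff dimension of the limit set from above. Representations with exponent equal or close to the conformal dimension were known in special geometric situations, such as rank one lattices \cite{Pan89}, Hitchin representations \cite{PS17} and books of $I$-bundles \cite{CMT99}.

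Let us describe the construction. As in the theory of special cube complexes \cite{HW08} and in \cite{DFWZ}, we attach a linear map to each hyperplane, so that crossing hyperplanes get commuting maps. Ours are unipotent, and their product along a geodesic is a weighted sum over chains of nested half-spaces. We think of such a chain as a random process that jumps along the geodesic. The gap $\alpha_1$ is then the rate at which the process forgets its starting point.

It has to forget two things. The first is its position transverse to the geodesic. This is handled by Lipschitz partitions of unity on $\partial\Gamma$, and it is where admissibility is used. The second is the time of its first jump. Here there is a difficulty: jumps must be long for the half-spaces to be nested, and a renewal process with long jumps normally mixes slowly. We use a jump law derived from Dickman's function, which has arbitrarily long jumps and still mixes faster than any exponential.

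\subsection{Organization of the paper}

Section \ref{sec:metrics} relates admissible metrics to conformal dimension. Section \ref{sec:boxes} covers the space of geodesics by boxes adapted to the cube complex. Section \ref{sec:graph} defines the jump process and proves the main estimate. Section \ref{sec:reps} turns it into a representation and proves Theorem \ref{thm:B}. Section \ref{sec:exponents} proves Theorem \ref{thm:A} and gives examples. Appendix \ref{app:renewal} constructs the jump law.

\section{Admissible metrics and conformal dimension}\label{sec:metrics}

This section is preparatory and does not use a cubulation. It is an equivariant form of the description of conformal dimension by weight functions, due to Keith--Kleiner and Carrasco Piaggio \cite{Car13}; see \cite{HMT20} for the related notion of equivariant conformal dimension.

We use two standard facts about $d\in\mathcal D_\Gamma$ (see \cite{Coo93} and \cite[Theorems 2.3 and A.1]{BHM11}). First, $d$ is additive along word geodesics up to a bounded error, so $d(g,[x,y])$ is the Gromov product of $x$ and $y$ at $g$ up to a bounded error. Second, a metric comparable to $q_1$ is Ahlfors $h(d)$-regular and quasisymmetric to any visual metric. Thus
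\begin{equation}\label{eq:confdim}
\Confdim\partial\Gamma\leq h(d)\quad\text{for every admissible }d.
\end{equation}

\subsection{A criterion for admissibility}

Let $n(x,y)$ be the word distance from $1$ to $[x,y]$, with $n(x,x)=\infty$. By hyperbolicity there is $C_0$ with
$$n(x,z)\geq\min\{n(x,y),n(y,z)\}-C_0.$$
Put $\mathcal A_R=\{g:R-C_0\leq|g|\leq R\}$. Given a metric $\delta$ inducing the topology of $\partial\Gamma$, define
$$w_\delta(g)=\sup\{\delta(x,y):g\in[x,y],\ |g|=n(x,y)\},$$
with $\sup\emptyset=0$.

\begin{lemma}\label{lem:criterion}
There are $\Lambda,R_0>0$, depending on $\delta$, with the following property. If $d\in\mathcal D_\Gamma$ and $R\geq R_0$ satisfy $e^{-d(1,g)}\geq\Lambda w_\delta(g)$ for all $g\in\mathcal A_R$, then $d$ is admissible.
\end{lemma}

\begin{proof}
By compactness, we can choose $\Lambda$ so that $\delta(x,y)\geq2/\Lambda$ when $1\in[x,y]$. Then choose $R_0>C_0$ so that $\delta(x,y)\leq1/\Lambda$ when $n(x,y)>R_0$. Let $c=\min_{|g|\leq R}e^{-d(1,g)}$. We prove by induction on $m$ that every chain $x_0,\ldots,x_m$ in $\partial\Gamma$ satisfies
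\begin{equation}\label{eq:chain}
\sum_{i=1}^m q_g(x_{i-1},x_i)\geq c\quad\text{for all }g\in[x_0,x_m].
\end{equation}
We may assume $g=1$. If $n(x_{i-1},x_i)\leq R$ for some $i$, that term alone is at least $c$. This covers the case $m=1$.

Otherwise put $i_0=0$, and let $i_j$ be the first index after $i_{j-1}$ with $n(x_{i_{j-1}},x_{i_j})\leq R$, for as long as there is one. Let $i_J$ be the last of these indices, so that $n(x_{i_J},x_m)>R$. Choose $g_j\in[x_{i_{j-1}},x_{i_j}]$ of least word length. The minimality of $i_j$ gives $g_j\in\mathcal A_R$. In particular, the subchain from $i_{j-1}$ to $i_j$ is not the whole chain, and \eqref{eq:chain} applies to it at $g_j$. The triangle inequality for $d$ gives $q_1\geq e^{-d(1,g_j)}q_{g_j}$. Therefore
$$\sum_{i=1}^m q_1(x_{i-1},x_i)\geq c\Lambda\sum_{j=1}^J\delta(x_{i_{j-1}},x_{i_j})\geq c\Lambda\big(\delta(x_0,x_m)-\delta(x_{i_J},x_m)\big)\geq c.$$

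Now apply \eqref{eq:chain} at a point $g\in[x_0,x_m]$ that is $d$-closest to $1$. We get $\sum_i q_1(x_{i-1},x_i)\geq c\,q_1(x_0,x_m)$. So the infimum of these sums over all chains is a metric lying between $cq_1$ and $q_1$.
\end{proof}

\begin{prop}\label{prop:summable}
If $\sum_g w_\delta(g)^Q<\infty$, there is an admissible $d\in\mathcal D_\Gamma$ with $h(d)\leq Q$.
\end{prop}

\begin{proof}
For large $R$ there is a positive function $f$ on $S\cup\mathcal A_R$ with $f(g^{-1})=f(g)$, with $f\geq\Lambda w_\delta$ on $\mathcal A_R$, and with $\sum f^Q<1$. Let $d$ be the path metric of the Cayley graph for $S\cup\mathcal A_R$ in which the generator $g$ has length $-\log f(g)>0$. Then $d\in\mathcal D_\Gamma$, and $d$ is admissible by Lemma \ref{lem:criterion}. Finally,
$$\sum_g e^{-Qd(1,g)}\leq\sum_{j\geq0}\Big(\sum f^Q\Big)^j<\infty.\qedhere$$
\end{proof}

\subsection{Two sources of summable weights}

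\begin{lemma}\label{lem:ahlfors}
If $\delta$ is Ahlfors $Q_0$-regular and quasisymmetric to a visual metric, then $\sum_g w_\delta(g)^Q<\infty$ for all $Q>Q_0$.
\end{lemma}

\begin{proof}
For each $g$ with $|g|=n$ and $w_\delta(g)>0$, choose a pair $x_g,y_g$ realizing at least half of the supremum. Let $B_g$ be the visual ball centered at $x_g$ whose radius is the visual distance to $y_g$. These balls have bounded overlap, because $g$ is at bounded distance from the $n$-th point of any ray from $1$ to $B_g$. By quasisymmetry, $B_g$ contains a $\delta$-ball of radius $w_\delta(g)/C$. Hence $\sum_{|g|=n}w_\delta(g)^{Q_0}$ is bounded in $n$. Quasisymmetric maps of bounded uniformly perfect spaces are H\"older \cite[Chapter 11]{Hei01}, so $w_\delta(g)$ decays exponentially in $|g|$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:anosov}
Let $\rho$ be projective Anosov with limit maps $(\xi,\xi^{op})$, and let $\delta(x,y)$ be the angle between the lines $\xi(x)$ and $\xi(y)$. Then $w_\delta(g)\leq Ce^{-\alpha_1(\kappa(\rho(g)))}$.
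\end{lemma}

\begin{proof}
Let $Y_g$ be the hyperplane orthogonal to the direction most expanded by $\rho(g)$. The limit maps are continuous and transverse, and $Y_g\to\xi^{op}(z)$ whenever $g^{-1}\to z\in\partial\Gamma$ (see \cite[Section 4]{BPS19}). If $g$ is a point of $[x,y]$ closest to $1$, then $g^{-1}x$ and $g^{-1}y$ have bounded Gromov product with $g^{-1}$. By compactness, for $|g|$ large, the lines $\xi(g^{-1}x)$ and $\xi(g^{-1}y)$ make a definite angle with $Y_g$. The matrix $\rho(g)$ sends all such lines into a ball of radius $Ce^{-\alpha_1(\kappa(\rho(g)))}$.
\end{proof}

\section{Boxes and half-spaces}\label{sec:boxes}

Here we parametrize the geodesics of $\Gamma$, and cover them by boxes, each of which comes with a half-space. Fix $\eta\in(0,1/2)$, an admissible $d\in\mathcal D_\Gamma$, and a metric $\delta$ comparable to $q_1$.

Let $X$ be a CAT(0) cube complex on which $\Gamma$ acts properly and cocompactly. We give it the $\ell^1$ metric $d_X$, fix a vertex $o$, and identify $\partial X$ with $\partial\Gamma$. Geodesics in $X$ will be edge paths. After subdividing $X$, no element of $\Gamma$ exchanges the two sides of a hyperplane, and every element of infinite order translates along a bi-infinite geodesic \cite{Hag23}.

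\subsection{A continuous time}

The Busemann functions of $d$ need not be continuous on $\partial\Gamma$. We replace them by those of a nearby Green metric; such approximations also appear in \cite{CMR26}.

\begin{lemma}\label{lem:clock}
There are numbers $b_y(g,g')$, for $g,g'\in\Gamma$ and $y\in\partial\Gamma$, that are continuous in $y$, invariant under $\Gamma$, and satisfy $b_y(g,g')+b_y(g',g'')=b_y(g,g'')$. Moreover,
$$(1-\eta)d(g,g')-C\leq b_y(g,g')\leq d(g,g')+C$$
whenever $g'$ lies on a word geodesic ray from $g$ to $y$.
\end{lemma}

\begin{proof}
Fix $a>h(d)$ and put $s=2a/\eta$. Let $\mu(g)$ be $e^{-sd(1,g)}$ if $|g|=n$, a constant $c>0$ if $g\in S$, and zero otherwise. For $n$ large and $c$ small we have $\sum_g\mu(g)e^{(s-a)d(1,g)}\leq1/2$. The Green function $G(g,g')=\sum_{j\geq0}\mu^{*j}(g^{-1}g')$ then satisfies $G\leq2e^{-(s-a)d}$, by the triangle inequality. Cutting a word geodesic into pieces of length $n$ gives
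$$G(1,g)\geq c^n e^{-s(d(1,g)+C|g|/n+C)}\geq c'e^{-(s+a)d(1,g)},$$
provided $n$ is large enough.

Ancona's theorem \cite{Anc88}, \cite[Section 27]{Woe00} applies to finitely supported generating measures of mass less than one. It says that $G(g,g'')$ is comparable to $G(g,g')G(g',g'')$ when $g'$ is on a geodesic from $g$ to $g''$, and that $z\mapsto G(g',z)/G(g,z)$ extends continuously to $\partial\Gamma$. So we can take
$$b_y(g,g')=\frac1{s+a}\lim_{z\to y}\log\frac{G(g',z)}{G(g,z)}.\qedhere$$
\end{proof}

\subsection{Boxes}

Half-spaces $\hs$ of $X$ are closed. We write $\hs^*$ for the opposite half-space, $\hat\hs=\hs\cap\hs^*$ for the hyperplane, $\overline\hs$ for the closure in $X\cup\partial\Gamma$, and $\partial\hs=\overline\hs\cap\partial\Gamma$.

\begin{lemma}\label{lem:wall}
For distinct $x,y\in\partial\Gamma$ there is a half-space $\hs$ with $x\notin\partial\hs$ and $y\notin\partial\hs^*$.
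\end{lemma}

\begin{proof}
Take a geodesic from $x$ to $y$, and a half-space $\hs$ that it enters. If $y\in\partial\hs^*$, then by convexity $\hs^*$ contains a ray from the crossing edge to $y$. So the geodesic stays forever within a uniform distance $C$ of $\hat\hs$ after crossing it. A ball of radius $C$ meets boundedly many hyperplanes, so this happens for finitely many $\hs$. The same argument applies to $x$.
\end{proof}

The group acts on $\{(x,y,t)\in\partial\Gamma^2\times\RR:x\neq y\}$ by
$$g^{-1}(x,y,t)=(g^{-1}x,g^{-1}y,t-b_y(1,g)).$$
The right-hand side lies in a fixed compact set when $g$ is near $[x,y]$ and $b_y(1,g)$ is near $t$, and only then. By Lemma \ref{lem:clock}, the action is proper and cocompact.

Lemma \ref{lem:wall} and an equivariant partition of unity now give a finite set $\mathcal T$, an integer $s_0$, and the following data for each $\tau\in\mathcal T$:
\begin{itemize}
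\item a half-space $\hs_\tau$, and open sets $U_\tau^\pm\subset\partial\Gamma$ with $\overline{U_\tau^-}\cap\partial\hs_\tau=\emptyset=\overline{U_\tau^+}\cap\partial\hs_\tau^*$;
\item compact sets $K_\tau^\pm\subset U_\tau^\pm$, and a continuous function $\chi_\tau\geq0$ with compact support in $K_\tau^-\times K_\tau^+\times(-s_0,s_0)$.
\end{itemize}
A \emph{box} is a pair $p=(g_p,\tau)\in\Gamma\times\mathcal T$. We denote by $\hs_p$, $U_p^\pm$, $K_p^\pm$ and $\delta_p$ the translates by $g_p$ of $\hs_\tau$, $U_\tau^\pm$, $K_\tau^\pm$ and $\delta$. We put $\chi_p(x,y,s)=\chi_\tau(g_p^{-1}x,g_p^{-1}y,s)$ and $b_y(p,p')=b_y(g_p,g_{p'})$. The partition of unity reads
\begin{equation}\label{eq:unity}
\sum_p\chi_p\big(x,y,t-b_y(1,g_p)\big)=1\quad\text{for all }x\neq y\text{ and }t\in\RR.
\end{equation}
Note that $U_p^-\subset\partial\hs_p^*$ and $U_p^+\subset\partial\hs_p$.

\begin{lemma}\label{lem:boxes}
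There is $C_1$ with the following properties, for all $(x,y)\in U_p^-\times U_p^+$.
\begin{enumerate}
\item Every geodesic from $x$ to $y$ enters $\hs_p$, through an edge within $C_1$ of $g_po$.
\item Suppose that also $(x,y)\in U_{p'}^-\times U_{p'}^+$, and that $b=b_y(p,p')\geq C_1$. Then $\overline{\hs_p^*}\cap\overline{\hs_{p'}}=\emptyset$, $|g_p^{-1}g_{p'}|\leq C_1b$, and
$$\delta_{p'}\leq C_1e^{-b}\delta_p\ \text{ on }\partial\hs_p^*,\qquad\delta_p\leq C_1e^{-b}\delta_{p'}\ \text{ on }\partial\hs_{p'}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, Gromov products at $g_po$ are uniformly bounded on $\overline{\hs_p^*}\times U_p^+$ and on $U_p^-\times\overline{\hs_p}$. So $g_po$ is at bounded distance from a point $m_p$ of the geodesic. Moreover, up to a bounded error, the nearest point projection to the geodesic sends $\overline{\hs_p^*}$ before $m_p$ and $\overline{\hs_p}$ after $m_p$. This proves (1).

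In (2), Lemma \ref{lem:clock} shows that $m_{p'}$ comes long after $m_p$, with $b-C\leq d(g_p,g_{p'})\leq2b+C$. The first two claims follow. If $z,z'\in\partial\hs_p^*$, then all of $[z,z']$ projects before $m_p$, up to a bounded error. So every geodesic from $g_{p'}$ to $[z,z']$ passes near $g_p$, and
$$d(g_{p'},[z,z'])\geq b+d(g_p,[z,z'])-C.$$
Since $\delta_p$ is comparable to $q_{g_p}$, this is the first inequality. The second is symmetric.
\end{proof}

\section{A weighted graph and its transfer operator}\label{sec:graph}

We now define a $\Gamma$-invariant weighted directed graph, and count the solutions of its transfer equation along a geodesic. There are three parameters, chosen in this order: a large $D$, a larger $D'$, and a small $\varepsilon$ with $1/\varepsilon\in\ZZ$. The constants $C$, $C_2$, $C_3$, and those in $O(\cdot)$, do not depend on them.

\subsection{States and arrows}

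We require that
\begin{equation}\label{eq:D}
D-2s_0\geq C_1,\qquad C_1e^{-(D-2s_0)}\leq1/4,
\end{equation}
and that $U_\tau^\pm$ contains the closed $5\varepsilon$-neighborhood of $K_\tau^\pm$. Let $k$ be the probability density on $[D,\infty)$ given by Lemma \ref{lem:renewal}, and let $k_0=k\,\mathbf 1_{[D,D']}$.

Let $Z$ be a maximal $\varepsilon/2$-separated subset of $(\partial\Gamma,\delta)$. Let $(\psi_z)_{z\in Z}$ be the partition of unity obtained by normalizing the functions $\max\{0,1-\delta(z,\cdot)/\varepsilon\}$. As $\delta$ is Ahlfors regular, there is $C_2$ such that closed $2\varepsilon$-balls contain at most $C_2$ points of $Z$, and each $\psi_z$ is $C_2/\varepsilon$-Lipschitz. We write $Z_p$ and $\psi^p_z$ for the translates by $g_p$.

A \emph{state} is a tuple $\sigma=(p,x,y,s)$, where $p$ is a box and
$$x\in Z_p\cap U_p^-,\qquad y\in Z_p\cap U_p^+,\qquad s\in\varepsilon\ZZ\cap[-s_0,s_0).$$
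We put $g_\sigma=g_p$ and $\hs_\sigma=\hs_p$. The set $\Sigma$ of states has finitely many $\Gamma$-orbits.

Let $\omega\in\{2,3\}$, and let $\sigma'=(p',x',y',s')$ be a second state. If $x\in U_{p'}^-$ and $y'\in U_p^+$, define
\begin{equation}\label{eq:weight}
a(\sigma',\sigma)=\varepsilon\,e^{\omega t}\,k_0(t)\,\chi_p(x,y,s)\,\psi^{p'}_{x'}(x)\,\psi^p_y(y'),\qquad t=s'-s+b_{y'}(p,p').
\end{equation}
Otherwise put $a(\sigma',\sigma)=0$. We draw an \emph{arrow} $\sigma\to\sigma'$ when $a(\sigma',\sigma)\neq0$. Lemma \ref{lem:boxes}(2) applies to every arrow, with the pair $(x,y')$ and $D-2s_0\leq b\leq D'+2s_0$. So there are finitely many $\Gamma$-orbits of arrows, and every arrow satisfies
\begin{equation}\label{eq:nested}
\overline{\hs_\sigma^*}\cap\overline{\hs_{\sigma'}}=\emptyset.
\end{equation}

\subsection{The operator along a geodesic}

Let $(v_n)_{n\in\ZZ}$ be a geodesic of $X$ from $\zeta^-$ to $\zeta^+$, and let $\hs_n$ be the half-space entered by the edge from $v_{n-1}$ to $v_n$. Choose $g_n\in\Gamma$ with $g_no$ closest to $v_n$, and put $t_n=b_{\zeta^+}(1,g_n)$. By Lemma \ref{lem:clock},
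\begin{equation}\label{eq:times}
t_n-t_m\geq(n-m)/C-C\quad\text{for }m\leq n.
\end{equation}

A box or a state is \emph{crossed} if its half-space is $\hs_n$ for some $n\leq0$. For a crossed state $\sigma$ we call this index $n(\sigma)$. Let $\mathcal P$ be the set of crossed boxes $p$ with $\delta_p(\zeta^\pm,K_p^\pm)\leq2\varepsilon$ for both signs. For $p\in\mathcal P$, put
$$Z_p^\pm=\{z\in Z_p:\delta_p(z,\zeta^\pm)\leq2\varepsilon\}\subset U_p^\pm.$$
The \emph{core} is the set of states $(p,x,y,s)$ with $p\in\mathcal P$, $x\in Z_p^-$ and $y\in Z_p^+$.

\begin{defi}
A bounded operator on a Banach space is \emph{$(M,m)$-regular} if it has a linear right inverse of norm at most $M$, and its kernel has dimension $m$.
\end{defi}

We will use two elementary properties.
\begin{itemize}
\item[(R1)] If $F$ is $(M,m)$-regular and $\|F'\|\leq1/(2M)$, then $F+F'$ is $(2M,m)$-regular. Indeed, if $R$ is the right inverse, then $F+F'=F(I+RF')$.
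\item[(R2)] A block triangular operator with regular diagonal blocks is regular. The dimensions of the kernels add up. Back substitution bounds the right inverse in terms of those of the diagonal blocks and the norm of the operator.
\end{itemize}
For $\theta\in\{-\eta,\eta,1-\eta\}$, put $m_\theta=0$ if $\theta<0$ and $m_\theta=1$ if $\theta>0$. The following is the main estimate of the paper.

\begin{prop}\label{prop:main}
There are $D,D',\varepsilon$ and $M\geq1$ such that the following holds for $\omega\in\{2,3\}$ and $\theta\in\{-\eta,\eta,1-\eta\}$. Take any geodesic, and any set $\mathcal S$ of crossed states that contains the core. Let $a$ act by $(au)(\sigma')=\sum_{\sigma\in\mathcal S}a(\sigma',\sigma)u(\sigma)$ on the functions $u:\mathcal S\to\CC$ with finite norm
$$\|u\|=\sup_{\sigma\in\mathcal S}e^{(\theta-\omega)t_{n(\sigma)}}|u(\sigma)|.$$
Then $I-a$ is $(M,m_\theta)$-regular.
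\end{prop}

\begin{proof}
We treat a model with continuous time, then the core, and then the remaining states.

\textbf{Step 1: the model.} For $p\in\mathcal P$, put
$$I_p=b_{\zeta^+}(1,g_p)+[-s_0,s_0),\qquad\chi_p(t)=\chi_p\big(\zeta^-,\zeta^+,t-b_{\zeta^+}(1,g_p)\big).$$
If $\hs_p=\hs_n$, then $I_p$ is at bounded distance from $t_n$, by Lemma \ref{lem:boxes}(1). The same holds for every box contributing to \eqref{eq:unity} at $(\zeta^-,\zeta^+)$. So there is $C_3$ such that
\begin{equation}\label{eq:cutoff}
I_p\subset(-\infty,t_0+C_3]\ \text{ for }p\in\mathcal P,\qquad\sum_{p\in\mathcal P}\chi_p(t)=1\ \text{ for }t\leq t_0-C_3.
\end{equation}
This sum is at most $1$ for all $t$. We require $D\geq2C_3$.

Consider the families $u=(u_p)_{p\in\mathcal P}$ of Borel maps $u_p:I_p\to\CC^{Z_p^-}\otimes\CC^{Z_p^+}$, with the norm $\sup_{p,t}e^{\theta t}|u_p(t)|_\infty$. Define
$$(Pu)_{p'}(t')=\sum_{p\in\mathcal P}\int_{I_p}k(t'-t)\,\chi_p(t)\,(\Phi_{p'p}\otimes\Psi_{p'p})\,u_p(t)\,dt,$$
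where $\Phi_{p'p}$ and $\Psi_{p'p}$ are the matrices
$$\Phi_{p'p}(x',x)=\psi^{p'}_{x'}(x),\qquad\Psi_{p'p}(y',y)=\psi^p_y(y').$$

Suppose that $k(t'-t)\neq0$, with $t\in I_p$ and $t'\in I_{p'}$. Lemma \ref{lem:boxes}(2) applies with the pair $(\zeta^-,\zeta^+)$ and $b\geq t'-t-2s_0$. For $x\in Z_p^-$ it gives
$$\delta_{p'}(x,\zeta^-)\leq2\varepsilon C_1e^{-b}\leq\varepsilon/2.$$
So every $x'$ with $\psi^{p'}_{x'}(x)\neq0$ lies in $Z_{p'}^-$, and the columns of $\Phi_{p'p}$ sum to one. In the same way, the rows of $\Psi_{p'p}$ sum to one. The Lipschitz bound on the partition of unity gives
$$\Phi_{p'p}(x',x)=\psi^{p'}_{x'}(\zeta^-)+O(e^{-(t'-t)}),\qquad\Psi_{p'p}(y',y)=\psi^p_y(\zeta^+)+O(e^{-(t'-t)}).$$
The factors $\varepsilon$ and $1/\varepsilon$ have cancelled here.

Split $\CC^{Z_p^-}$ into the line spanned by $(\psi^p_x(\zeta^-))_x$ and the vectors of sum zero. Split $\CC^{Z_p^+}$ into the constant vectors and the vectors $f$ with $\sum_y\psi^p_y(\zeta^+)f(y)=0$. The projections are uniformly bounded, as the dimensions are at most $C_2$. The matrix $\Phi_{p'p}$ preserves the vectors of sum zero, and $\Psi_{p'p}$ preserves the constants. So each is triangular, with diagonal blocks $1$ and $O(e^{-(t'-t)})$.

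It follows that $P$ is block triangular, with four diagonal blocks. Three of them have norm at most
$$C\int_D^\infty k(t)e^{(\theta-1)t}\,dt\leq Ce^{-\eta D}.$$
We now fix $D$ so that this is at most $1/2$. The fourth block acts on scalar families by
$$(P^0u)_{p'}=(k*U)|_{I_{p'}},\qquad U=\sum_{p\in\mathcal P}\chi_pu_p.$$
Since $D\geq2C_3$, only the values of $U$ on $(-\infty,t_0-C_3]$ are used. By \eqref{eq:cutoff}, the solutions of $u-P^0u=f$ correspond bijectively, through $u_p=f_p+k*U$, to the solutions on this half-line of
$$U-k*U=\sum_{p\in\mathcal P}\chi_pf_p.$$
Lemma \ref{lem:renewal} shows that $I-P^0$ is regular with kernel of dimension $m_\theta$. Also, $\|P\|\leq C\int k(t)e^t\,dt<\infty$. By (R2), $I-P$ is $(M_1,m_\theta)$-regular, where $M_1$ depends on $D$ but not on $\varepsilon$ or on the geodesic.

\textbf{Step 2: the core.} Let $P'$ be defined like $P$, with $k_0$ in place of $k$. Then $\|P-P'\|\leq C\int_{D'}^\infty k(t)e^t\,dt$. We fix $D'$ so that this is at most $1/(4M_1)$.

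For a core state $\sigma=(p,x,y,s)$, put $t(\sigma)=s+b_{\zeta^+}(1,g_p)$. This differs from $t_{n(\sigma)}$ by a bounded amount. So, on the core, we may replace $a$ by
$$\tilde a(\sigma',\sigma)=e^{-\omega t(\sigma')}a(\sigma',\sigma)e^{\omega t(\sigma)},$$
acting on functions with the norm $\sup e^{\theta t(\sigma)}|u(\sigma)|$. Let $\jmath$ embed these functions in the space of Step 1, by giving the $(x,y)$ coordinate of $u_p$ the value $u(\sigma)$ on $[t(\sigma),t(\sigma)+\varepsilon)$. Let $\pi$ average over these intervals, so that $\pi\jmath=I$.

We claim that $\|\jmath\tilde a\pi-P'\|\to0$ as $\varepsilon\to0$, uniformly in the geodesic. Both are integral operators. By Lemma \ref{lem:boxes}(2), both kernels vanish unless $g_p^{-1}g_{p'}$ lies in a finite set independent of $\varepsilon$. Both contain the factor $\psi^{p'}_{x'}(x)\psi^p_y(y')\in[0,1]$. When this factor is nonzero, the conditions $x\in U_{p'}^-$ and $y'\in U_p^+$ hold, by our requirement on $5\varepsilon$-neighborhoods. The remaining factors are
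$$e^{\omega\Delta}\,k_0\big(t(\sigma')-t(\sigma)+\Delta\big)\,\chi_p(x,y,s)\qquad\text{and}\qquad k_0(t'-t)\,\chi_p(t),$$
where $\Delta=b_{y'}(p,p')-b_{\zeta^+}(p,p')$, and $t,t'$ are within $\varepsilon$ of $t(\sigma),t(\sigma')$. Up to translation, only finitely many functions $\chi_p$ and $y\mapsto b_y(p,p')$ occur, and they are uniformly continuous. So $\Delta$ and $\chi_p(x,y,s)-\chi_p(t)$ tend to zero uniformly. The function $k_0$ has compact support and is continuous except for two jumps. Hence the difference of the kernels tends to zero in $L^1(dt)$, uniformly in the other variables. This proves the claim.

We fix $\varepsilon$ so that $\|\jmath\tilde a\pi-P'\|\leq1/(4M_1)$. By (R1), $I-\jmath\tilde a\pi$ is $(2M_1,m_\theta)$-regular. Its kernel is $\jmath(\ker(I-\tilde a))$. If $R$ is its right inverse, then $\pi R\jmath$ is a right inverse of $I-\tilde a$. This proves the proposition when $\mathcal S$ is the core.

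\textbf{Step 3: the other states.} Let $\sigma\to\sigma'$ be an arrow between crossed states. Then $x,\zeta^-\in\partial\hs_p^*$ and $y',\zeta^+\in\partial\hs_{p'}$. Lemma \ref{lem:boxes}(2) and \eqref{eq:D} give
$$\delta_{p'}(x',\zeta^-)\leq\varepsilon+\tfrac14\delta_p(x,\zeta^-),\qquad\delta_p(y,\zeta^+)\leq\varepsilon+\tfrac14\delta_{p'}(y',\zeta^+).$$
So the condition $\delta_p(x,\zeta^-)\leq2\varepsilon$ is preserved along arrows, and the condition $\delta_p(y,\zeta^+)\leq2\varepsilon$ is preserved against them. Moreover, there is $J=J(\varepsilon)$ such that the first holds at the end, and the second at the start, of any path of $J$ arrows in $\mathcal S$.

Let $\mathcal S_1\subset\mathcal S$ consist of the states with $\delta_p(x,\zeta^-)>2\varepsilon$. Let $\mathcal S_2$ be the core, and let $\mathcal S_3$ be the rest. No arrow goes from $\mathcal S_2\cup\mathcal S_3$ to $\mathcal S_1$, and no path of length $J$ ends in $\mathcal S_1$. A state with an outgoing arrow has $x\in K_p^-$ and $y\in K_p^+$, so it lies in the core if it satisfies both conditions. Hence no arrow goes from $\mathcal S_3$ to $\mathcal S_2$, and no path of length $J$ starts in $\mathcal S_3$.

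Thus $a$ is block triangular, and its blocks on $\mathcal S_1$ and $\mathcal S_3$ are nilpotent of order at most $J$. Arrows increase $n(\sigma)$ by \eqref{eq:nested}, and they form finitely many orbits. Since $\omega>\theta$, \eqref{eq:times} bounds $\|a\|$ independently of $\mathcal S$ and of the geodesic. We conclude by Step 2 and (R2).
\end{proof}

\section{Representations from the cube complex}\label{sec:reps}

We fix the weighted graph of Proposition \ref{prop:main}, and turn it into a finite-dimensional representation of a finite index subgroup. Keeping the dimension finite creates unwanted interactions between half-spaces. Separability lets us push them to long range, where they are negligible.

\subsection{Passing to finite index}

By Agol \cite{Ago13} and Haglund--Wise \cite{HW08}, $\Gamma$ is virtually torsion-free, and its quasiconvex subgroups are closed in the profinite topology. This includes the trivial subgroup. By Minasyan \cite{Min06}, products of quasiconvex subgroups are then closed as well. Stabilizers of hyperplanes are quasiconvex.

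By \eqref{eq:nested}, hyperbolicity, and the finiteness of the set of orbits of arrows, there is $r_0\geq C_1$ such that
\begin{equation}\label{eq:bridge}
\begin{gathered}
\text{for every arrow }\sigma\to\sigma'\text{, every geodesic from }\hs_\sigma^*\text{ to }\hs_{\sigma'}\\
\text{has a vertex within }r_0\text{ of both }g_\sigma o\text{ and }g_{\sigma'}o.
\end{gathered}
\end{equation}
A shortest such geodesic has bounded length. So the total weight of the arrows between two given hyperplanes is bounded by a constant $W$.

Let $r>r_0$ be a large integer, to be fixed below. Choose a torsion-free normal subgroup $\Gamma_1$ of finite index whose nontrivial elements move every vertex by more than $2r$. Let $E=\RR^{\Gamma_1\backslash\Sigma}$, with the supremum norm, and let $e_\sigma$ be the basis vector given by the orbit of $\sigma$. For a half-space $\hs$ and a hyperplane $H$, define an endomorphism of $E$ by
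$$A(\hs,H)=\sum_{\hat\hs_\sigma=H,\ \hs_{\sigma'}=\hs}a(\sigma',\sigma)\,e_{\sigma'}e_\sigma^*\ -\sum_{\hat\hs_\sigma=H,\ \hs_{\sigma'}=\hs^*}a(\sigma',\sigma)\,e_{\sigma'}e_\sigma^*.$$
This is $\Gamma_1$-invariant, has norm at most $W$, and changes sign when $\hs$ is replaced by $\hs^*$. By \eqref{eq:nested}, it vanishes if $H$ equals or crosses $\hat\hs$.

Call the pair $(\hs,H)$ \emph{close} if $d_X(\hat\hs,H)\leq r$.

\begin{lemma}\label{lem:separable}
There is a finite index normal subgroup $\Gamma_0$ of $\Gamma$, contained in $\Gamma_1$, with the following property. If $(\hs,H)$ and $(\hs',H')$ are close pairs with $\hs'\in\Gamma_0\hs$ and $H'\in\Gamma_0H$, then they lie in the same $\Gamma_1$-orbit.
\end{lemma}

\begin{proof}
There are finitely many $\Gamma_1$-orbits of close pairs. Two distinct orbits can violate the conclusion only if they have representatives $(\hs,H)$ and $(\hs,gH)$ with $g\in\Gamma_1$, and $\Gamma_0$ meets the double coset $\Stab_{\Gamma_1}(\hs)\,g\,\Stab_{\Gamma_1}(H)$. Since the orbits are distinct, this double coset does not contain $1$. It is profinitely closed, so we can choose $\Gamma_0$ to miss it, for each of the finitely many pairs of orbits.
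\end{proof}

Define $B(\hs,H)=A(\hs',H')$ if there is a close pair $(\hs',H')\in\Gamma_0\hs\times\Gamma_0H$, and $B(\hs,H)=0$ otherwise. By the lemma this is well defined. It depends only on the two orbits $\Gamma_0\hs$ and $\Gamma_0H$, and it agrees with $A$ on close pairs.

\subsection{The representation and its eigenvalues}

Let $V$ be the direct sum of one copy of $E$ for each $\Gamma_0$-orbit of hyperplanes, and let $\iota_H:E\to V$ be the inclusions. Define $\beta_\hs:V\to E$ by $\beta_\hs\iota_H=B(\hs,H)$, and put
$$T_\hs=I+\iota_{\hat\hs}\beta_\hs.$$
Since $B(\hs,\hat\hs)=0$ and $\beta_{\hs^*}=-\beta_\hs$, the map $T_\hs$ is unipotent with inverse $T_{\hs^*}$. Since $B$ vanishes on crossing pairs, $T_\hs$ and $T_{\hs'}$ commute when their hyperplanes cross.

To an edge path that enters the half-spaces $\hs_1,\ldots,\hs_n$ in this order, assign the \emph{transport} $T_{\hs_n}\cdots T_{\hs_1}$. It is trivial on backtracks and around squares, so it depends only on the endpoints of the path. It is also $\Gamma_0$-invariant. Letting $\rho_\omega(\gamma)$ be the transport from $\gamma o$ to $o$, we obtain a representation
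$$\rho_\omega:\Gamma_0\to SL(V).$$

For $\gamma\in\Gamma_0\setminus\{1\}$, choose a geodesic $(v_n)$ and $n_\gamma>0$ with $\gamma v_n=v_{n-n_\gamma}$. We use the notation of Section \ref{sec:graph} for it, and put $\ell=b_{\zeta^+}(1,\gamma^{-1})$. Lemma \ref{lem:clock} gives
\begin{equation}\label{eq:period}
(1-\eta)\ell_d(\gamma)\leq\ell\leq\ell_d(\gamma),\qquad t_{-jn_\gamma}=t_0-j\ell+O(1).
\end{equation}

\begin{prop}\label{prop:eigenvalues}
If $r$ is large enough, then for $\omega\in\{2,3\}$ and all $\gamma\in\Gamma_0\setminus\{1\}$, the first two entries of $\lambda(\rho_\omega(\gamma))$ satisfy
$$(\omega-\eta)\ell\leq\lambda_1\leq(\omega+\eta)\ell,\qquad\lambda_2\leq(\omega-1+\eta)\ell.$$
\end{prop}

\begin{proof}
Let $\theta\in\{-\eta,\eta,1-\eta\}$, so that $\omega-\theta\geq1$. Let $\mathcal B_\theta$ be the space of sequences $(z_n)_{n\leq0}$ in $E\otimes\CC$ with finite norm $\sup_ne^{(\theta-\omega)t_n}|z_n|$. Define an operator on it by
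$$(\mathbf Bz)_n=\sum_{m<n}B(\hs_n,\hat\hs_m)z_m.$$

\textbf{Step 1: the kernel of $I-\mathbf B$ has dimension $m_\theta$.} Let $\mathcal S$ be the set of crossed states with $d_X(g_\sigma o,v_{n(\sigma)})\leq r$. It contains the core, by Lemma \ref{lem:boxes}(1). By the choice of $\Gamma_1$, the map $\sigma\mapsto(n(\sigma),e_\sigma)$ is injective on $\mathcal S$. So the space of Proposition \ref{prop:main} is a coordinate subspace of $\mathcal B_\theta$. Extend $a$ by zero on the other coordinates. Then $I-a$ is $(M,m_\theta)$-regular on $\mathcal B_\theta$.

We compare the $(n,m)$ blocks of $a$ and $\mathbf B$. Both vanish for $m\geq n$, and both have norm at most $W$. Suppose that $0<n-m<r-r_0$. The pair $(\hs_n,\hat\hs_m)$ is close, so the block of $\mathbf B$ is $A(\hs_n,\hat\hs_m)$. Let $\sigma\to\sigma'$ be an arrow that contributes to it. The geodesic meets each of $\hs_m^*\cap\hs_n^*$, $\hs_m\cap\hs_n^*$ and $\hs_m\cap\hs_n$. So \eqref{eq:nested} forces $\hs_\sigma=\hs_m$ and $\hs_{\sigma'}=\hs_n$. Applying \eqref{eq:bridge} to the segment from $v_{m-1}$ to $v_n$ shows that $\sigma,\sigma'\in\mathcal S$. Hence the two blocks agree. Therefore
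$$\|\mathbf B-a\|\leq2W\sup_n\sum_{m\,:\,n-m\geq r-r_0}e^{-(\omega-\theta)(t_n-t_m)}.$$
The constants $M$, $W$ and $r_0$ do not depend on $r$ or $\gamma$. By \eqref{eq:times}, we can fix $r$ so that the right-hand side is at most $1/(2M)$ for every $\gamma$. Then (R1) proves the claim.

\textbf{Step 2: from the kernel to eigenvalues.} Let $T$ be the transport from $\gamma v_0$ to $v_0$, which is conjugate to $\rho_\omega(\gamma)$. Put
$$V_\theta=\Big\{u\in V\otimes\CC:\ \sup_{j\geq0}e^{(\omega-\theta)j\ell}|T^{-j}u|<\infty\Big\}.$$
For $u\in V_\theta$, let $u_n$ be its transport from $v_0$ to $v_n$, and put $z_n=\beta_{\hs_n}u_{n-1}$. Then
$$u_n-u_{n-1}=\iota_{\hat\hs_n}z_n,\qquad u_{-jn_\gamma}=T^{-j}u.$$
By \eqref{eq:period}, we have $z\in\mathcal B_\theta$, and $u_n\to0$ as $n\to-\infty$. So $u_n=\sum_{m\leq n}\iota_{\hat\hs_m}z_m$, which gives $z=\mathbf Bz$. Conversely, if $z=\mathbf Bz$ in $\mathcal B_\theta$, this series converges. Its sums satisfy $u_n=T_{\hs_n}u_{n-1}$ and $u_0\in V_\theta$. The two constructions are inverse to each other, so $\dim V_\theta=m_\theta$.

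The space $V_\theta$ contains the generalized eigenspaces of $T$ for eigenvalues of modulus greater than $e^{(\omega-\theta)\ell}$. It is contained in the sum of those for eigenvalues of modulus at least $e^{(\omega-\theta)\ell}$. So $\theta=-\eta$ gives the upper bound on $\lambda_1$, $\theta=\eta$ gives the lower bound on $\lambda_1$, and $\theta=1-\eta$ gives the bound on $\lambda_2$.
\end{proof}

\subsection{The realization theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
$(1)\Rightarrow(2)$. Replacing $d$ by $\theta d$ with $\theta$ close to $1$, we may assume that $d$ is admissible. Let $\rho_0=\rho_3\oplus\rho_2$. By Proposition \ref{prop:eigenvalues}, the first two entries of $\lambda(\rho_0(\gamma))$ are within $\eta\ell$ of $3\ell$ and $2\ell$. With \eqref{eq:period}, this gives
\begin{equation}\label{eq:final}
|\alpha_1(\lambda(\rho_0(\gamma)))-\ell_d(\gamma)|\leq3\eta\,\ell_d(\gamma)\quad\text{for }\gamma\in\Gamma_0.
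\end{equation}
Let $f_1,\ldots,f_j$ represent the cosets of $\Gamma_0$. Tensor induction gives a representation $\rho$ of $\Gamma$ whose restriction to $\Gamma_0$ is $\gamma\mapsto\bigotimes_i\rho_0(f_i^{-1}\gamma f_i)$. The first eigenvalue gap of a tensor product is the smallest of the first gaps of its factors, and $\ell_d$ is invariant under conjugation. So $\rho$ satisfies \eqref{eq:final} on $\Gamma_0$. Both sides are homogeneous under taking powers, so it satisfies \eqref{eq:final} on all of $\Gamma$.

The determinant of $\rho$ is $\pm1$. Adding it as a one-dimensional summand gives a representation into $SL_N(\RR)$, and does not change the two largest moduli of eigenvalues. Since $\eta$ was arbitrary, (2) follows.

$(2)\Rightarrow(3)$. Replace $\rho$ by its semisimplification, which has the same eigenvalues and a reductive Zariski closure. The simultaneous Abels--Margulis--Soifer lemma of Kassel--Potrie \cite[Corollary 1.8]{KP25} gives $C>0$ such that for every $g\in\Gamma$ there is $\gamma\in\Gamma$ with
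$$\|\lambda(\rho(\gamma))-\kappa(\rho(g))\|\leq C\quad\text{and}\quad|\ell_d(\gamma)-d(1,g)|\leq C.$$
The inequality in (3) follows, and it shows that $\rho$ is projective Anosov.

$(3)\Rightarrow(1)$. Given $\theta<1$, take $\eta<1-\theta$. For the metric $\delta$ of Lemma \ref{lem:anosov}, we get $w_\delta(g)e^{\theta d(1,g)}\to0$ as $|g|\to\infty$. So $\theta d$ is admissible by Lemma \ref{lem:criterion}.
\end{proof}

\section{Application to critical exponents}\label{sec:exponents}

It remains to combine the realization theorem with Section \ref{sec:metrics}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\rho$ be projective Anosov and $Q>h_\rho(\alpha_1)$. By Lemma \ref{lem:anosov} and Proposition \ref{prop:summable}, there is an admissible $d$ with $h(d)\leq Q$. By \eqref{eq:confdim}, we conclude that $\Confdim\partial\Gamma\leq h_\rho(\alpha_1)$.

Conversely, let $Q>\Confdim\partial\Gamma$. By Lemma \ref{lem:ahlfors} and Proposition \ref{prop:summable}, there is an admissible $d$ with $h(d)\leq Q$. A metric raised to a power $\theta\in(0,1]$ is again a metric, so $\theta d$ is admissible for all such $\theta$. We may therefore rescale $d$ so that $h(d)=Q$. For every $\eta\in(0,1)$, Theorem \ref{thm:B} now gives a projective Anosov representation with
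$$\frac Q{1+\eta}\leq h_\rho(\alpha_1)\leq\frac Q{1-\eta}.\qedhere$$
\end{proof}

The conformal dimension of $\partial\Gamma$ is a quasi-isometry invariant of $\Gamma$. It is zero if $\Gamma$ is virtually free, and at least one otherwise. Together with the bound on Hausdorff dimension from \cite{GMT23,PSW21}, this gives the following.

\begin{coro}
Among cubulated hyperbolic groups, $\inf_\rho h_\rho(\alpha_1)$ is a quasi-isometry invariant. It vanishes for virtually free groups and is at least one for all the others. For every $Q>\Confdim\partial\Gamma$, such a group has a projective Anosov representation whose limit set has Hausdorff dimension less than $Q$.
\end{coro}

\begin{ex}
Let $\Gamma$ be a uniform lattice of the right-angled Fuchsian building whose chambers are $p$-gons, with $q$ chambers along each edge, where $p\geq5$ and $q\geq3$. Subdividing the chambers into squares cubulates $\Gamma$. Bourdon's computation of the conformal dimension \cite{Bou97} gives
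$$\inf_\rho h_\rho(\alpha_1)=1+\frac{\log(q-1)}{\arccosh\frac{p-2}2}.$$
\end{ex}

\begin{ex}
Let $\Gamma$ be a hyperbolic group that splits as a finite graph of finitely generated free groups with cyclic edge groups, and is not virtually free. It is cubulated by Hsu--Wise \cite{HsW10}, and $\Confdim\partial\Gamma=1$ by Carrasco--Mackay \cite{CM22}. So it has Anosov representations whose exponent is arbitrarily close to $1$, and likewise for the Hausdorff dimension of the limit set.
\end{ex}

The formula for the infimum also holds for uniform lattices in rank one, cubulated or not, since by \cite{Pan89} the lattice embedding has exponent $\Confdim\partial\Gamma$. Our construction needs hyperplanes, and leaves the following open.

\medskip
\textbf{Question:} Is $\inf_\rho h_\rho(\alpha_1)=\Confdim\partial\Gamma$ for every non-elementary hyperbolic group that admits an Anosov representation?

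\appendix
\section{A renewal equation}\label{app:renewal}

This appendix supplies the jump law used in Section \ref{sec:graph}. For $\theta\in\RR$, let $\mathcal W_\theta$ be the space of Borel functions $U:(-\infty,0]\to\CC$ with finite norm $\sup_te^{\theta t}|U(t)|$. A function $f\in L^1([0,\infty),e^{\theta t}dt)$ acts boundedly on it by
$$(f*U)(t)=\int_0^\infty f(s)U(t-s)\,ds.$$
Translating the half-line does not change operator norms.

\begin{lemma}\label{lem:renewal}
For every $D>0$ there is a probability density $k$, which vanishes outside $[D,\infty)$, is continuous on $[D,\infty)$ and has all exponential moments, with the following property. The operator $U\mapsto U-k*U$ on $\mathcal W_\theta$ is invertible if $\theta<0$. If $0<\theta<1$, it has a bounded right inverse, and its kernel consists of the constants.
\end{lemma}

\begin{proof}
Dickman's function $\varrho$ is continuous on $[0,\infty)$, equals $1$ on $[0,1]$, and satisfies $u\varrho'(u)=-\varrho(u-1)$ for $u>1$. One has $0<\varrho(u)\leq1/\lfloor u\rfloor!$ (see \cite[Chapter III.5]{Ten15}), so its Laplace transform $\widehat\varrho$ is entire. The delay equation becomes $(z\widehat\varrho)'=e^{-z}\widehat\varrho$, that is,
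$$\widehat\varrho\,'(z)=\frac{e^{-z}-1}z\,\widehat\varrho(z).$$
The coefficient is entire and $\widehat\varrho(0)>0$. Hence $\widehat\varrho$ has no zeros in $\CC$.

Put $F(t)=\varrho(t/D)$ and $k=-F'$, so that $k(t)=\varrho(t/D-1)/t$ for $t\geq D$. This is a probability density with the stated support, continuity and moments, and $1-\widehat k=z\widehat F$. Let $e_0(t)=e^{-t}$ for $t\geq0$, and let $I$ be the unit for convolution. Comparing Laplace transforms gives
$$I-k=(I+F-k)*(I-e_0),$$
since the two factors have transforms $(z+1)\widehat F(z)$ and $z/(z+1)$.

The Paley--Wiener theorem for Volterra kernels \cite[Chapter 2, Theorem 4.1]{GLS90} says that $I+f$ is invertible in $\CC I\oplus L^1([0,\infty),e^{\theta t}dt)$ if $1+\widehat f$ has no zeros in $\{\operatorname{Re}z\geq-\theta\}$. For $\theta<1$ this applies to the first factor. It is therefore enough to prove the assertions for $I-e_0$.

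If $\theta<0$, convolution by $e_0$ has norm at most $1/(1-\theta)<1$. If $0<\theta<1$, then $f\mapsto f(t)-\int_t^0f(s)\,ds$ is bounded on $\mathcal W_\theta$, and integration by parts shows that it is a right inverse. Finally, $e_0*U$ satisfies $(e_0*U)'=U-e_0*U$. So $U=e_0*U$ holds exactly when $U$ is constant.
\end{proof}

\end{document}
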